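\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\comp}{\mathrm{comp}}
\newcommand{\smst}{\textsc{StackMST}}
\newcommand{\e}{\epsilon}
\newcommand{\sse}{\subseteq}
\newcommand{\sm}{\setminus}

\title{Polylogarithmic Hardness and a Sublogarithmic Algorithm\\ for Stackelberg MST Pricing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the {\em Stackelberg minimum spanning tree} problem, a leader prices the blue edges of an
$n$-node graph whose remaining edges have fixed costs. A follower then buys a minimum
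spanning tree, and the leader collects the prices of the blue edges in it. Since its
introduction by Cardinal et al.\ in 2007, the problem has been known to be APX-hard and to
have an $O(\log n)$-approximation that uses a single price.

We improve both bounds. Our main result is that, under the Exponential Time Hypothesis, no
polynomial-time algorithm achieves ratio $O\bigl((\log n)^{1/2-\e}\bigr)$ for any $\e>0$.
The best achievable ratio is therefore $(\log n)^{\Theta(1)}$. We also show that the
single-price algorithm is not asymptotically optimal, by giving a deterministic
$O(\log n/\sqrt{\log\log n})$-approximation.

Both proofs use the laminar family of threshold components, as Linhares and Swamy do for MST interdiction.
For the lower bound, we construct instances in which the revenue is determined by a
{\em color partition} problem, up to an error whose main term is carried by one chain of the
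laminar family.
\end{abstract}

\section{Introduction}
Network pricing problems model a seller who owns some links of a network and faces a
customer who minimizes cost. Raising the price of a link earns more if the link is sold, but
may drive the customer to a competitor. A basic example is the {\em Stackelberg minimum
spanning tree} problem (\smst)~\cite{Cardinal11}. The input is a multigraph $G=(V,R\cup B)$
with $n$ nodes. The {\em red} edges $R$ connect $V$ and have fixed costs
$\{c_e\geq 0\}_{e\in R}$. The {\em leader} gives each {\em blue} edge $e\in B$ a price in
$[0,\infty]$. The {\em follower} then buys a minimum spanning tree (MST), preferring blue
edges to red edges of equal weight. The leader wants to maximize the {\em revenue}, which is
the total price of the blue edges bought.

Problems of this kind originate in toll setting~\cite{LabbeMS98}. What makes \smst{}
difficult is that the leader competes with herself: selling one edge cheaply creates an
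alternative to her other edges, and lowers what she can charge for them. Giving all blue
edges the same price avoids this effect. Cardinal et al.~\cite{Cardinal11} showed that the
best single price is a $\min\{k,1+\ln|B|,1+\ln W\}$-approximation, and hence an
$O(\log n)$-approximation. Here $k$ is the number of distinct red costs, and $W$ is the
largest ratio between two positive red costs. They also proved APX-hardness. They left open
where the approximability lies between these two bounds, and in particular whether a constant
ratio is possible; Bil\`o et al.~\cite{Bilo15} raise the question again. To our knowledge,
the literature contains no asymptotic improvement of either bound.

\paragraph{Our results.}
Our main result (Theorem~\ref{hardthm}) is that, under the Exponential Time Hypothesis (ETH),
\smst{} has no polytime $O\bigl((\log n)^{1/2-\e}\bigr)$-approximation for any $\e>0$. The
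same holds with $k$ or $1+\log W$ in place of $\log n$. So each of the three guarantees of
the single-price algorithm is within roughly a square of the best possible, and the
approximability of \smst{} is polylogarithmic. The hard instances are simple graphs whose red
edges form a spanning tree.

Our second result (Theorem~\ref{algthm}) is a deterministic
$O(\log n/\sqrt{\log\log n})$-approximation. Thus a logarithmic factor, which is the
integrality gap of the LP in~\cite{Cardinal11}, can be beaten in polynomial time.

We do not determine the exact exponent of $\log n$, which we place between $1/2$ and $1$.
Section~\ref{limit} shows that our construction cannot give an exponent above $1/2$.

\paragraph{Our techniques.}
We use the same laminar family as the treatment of MST interdiction by Linhares and Swamy~\cite{LinharesS17}.
They view the components of the threshold subgraphs as the nodes of a rooted tree, write the
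MST weight as a weighted count of such nodes, and abstract their task into a selection
problem on that tree, called tree knapsack. The objective then splits into terms local to
the tree nodes, and they show that the resulting bound is off by at most the value of one
{\em chain}, i.e., one root-leaf path. We carry their view of the components over to pricing, where a similar chain term appears in our lower bound. (We need neither
their Lagrangian step nor their rounding theorem.)

Here the relevant components at threshold $t$ are those formed by the red edges and the
bought blue edges of weight less than $t$. The leader can sell an edge at price $t$ only by
joining two of them. For the lower bound, we make the red components form $N$ copies of a
tree of depth $L$, one for each element of a set $U$. A pricing then induces a partition of
$U$ at each tree node, and these partitions get finer as we descend. We place the blue edges
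so that the revenue at a node has two terms. One is the number of new parts created there.
The other is the value of the node's partition in an instance of the {\em color partition}
problem (Section~\ref{cp}). The first term telescopes along each chain and contributes at
most $N$ in total, whereas the second is collected at all $L$ depths. So for large $L$, the
optimal revenue tracks the optimal color partition (Lemma~\ref{translate}).

It remains to show that color partition is hard. We produce instances whose optimum is
either at least $N/K$ or at most $N/K^{2-o(1)}$. Taking $L=K^2$ gives a revenue gap of
$K^{1-o(1)}$, with $\log n=K^{2+o(1)}$. The reduction uses the constraint graph of Dinur and
Manurangsi~\cite{DinurM18}, built from random sets of clauses. We cannot use their theorem as
stated, since we need $K$ to be polynomial in the logarithm of the alphabet size, and we must
allow several labels per variable. We give a direct soundness proof that handles both points.
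A graph of high girth then turns one clique into a partition into cliques.

The algorithm works on the same laminar family. Within a window of $\Theta(\log\log n)$ price
scales, components made of many red components are so few that a single price accounts for
them. The other components can be broken into pairs of red components, which are small enough
to be priced by enumeration.

\paragraph{Related work.}
\smst{} is NP-hard on planar graphs and polytime solvable on graphs of bounded
treewidth~\cite{Cardinal13}. It has a $(7/4+\e)$-approximation when the red edges form a tree
and all other node pairs are blue edges~\cite{Bilo15}. The logarithmic guarantee for a single
price extends to general pricing problems~\cite{BalcanBM08,BriestHK12}. When the follower
buys a shortest path, an $O(\log|B|)$-approximation is given in~\cite{RochSM05}, and
$(2-\e)$-hardness in~\cite{BriestCKLN10}.

In MST interdiction, the leader deletes edges subject to a budget so as to make the MST
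heavy. Zenklusen~\cite{Zenklusen15} gave the first constant ratio, Linhares and
Swamy~\cite{LinharesS17} obtained $4$, and Luo et al.~\cite{Luo26} recently obtained $2+\e$.
Our lower bound shows that pricing is much harder than interdiction, although the two
problems share the same laminar structure.

\section{Preliminaries} \label{prelim}
We write $\log$ for $\log_2$, $[K]$ for $\{1,\dots,K\}$, and $\OPT$ for the optimal revenue.
A $\rho$-approximation returns prices with revenue at least $\OPT/\rho$. Let
$R_{<t}:=\{e\in R:c_e<t\}$, and let $\comp(H)$ be the number of components of $(V,H)$. An
edge set $F$ is {\em free over} $H$ if $\comp(H\cup F)=\comp(H)-|F|$; that is, $F$ is a
forest once $H$ is contracted. This property is preserved when $F$ or $H$ is replaced by a
subset.

\begin{lemma} \label{kruskal}
\begin{enumerate}[(i)]
\item For any prices and any $t$, the bought edges of weight more than $t$ are free over the
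set of all edges of weight at most $t$. Likewise, the bought edges of weight at least $t$ are
free over the set of all edges of weight less than $t$.
\item Let $p_1<\dots<p_r$, and let $F_1,\dots,F_r\sse B$ be such that each $F_i$ is free over
$R_{<p_i}\cup F_1\cup\dots\cup F_{i-1}$. Pricing each $F_i$ at $p_i$, and all other blue
edges at $\infty$, earns $\sum_ip_i|F_i|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The follower runs Kruskal's algorithm, scanning blue edges before red edges of the same
weight. After it has scanned a set $H$, its forest has the same components as $(V,H)$, and
each edge accepted later merges two components. This gives (i). In (ii), the edges scanned
before $F_i$ are exactly $R_{<p_i}\cup F_1\cup\dots\cup F_{i-1}$, so all of $F_i$ is accepted.
\end{proof}

\begin{claim} \label{pairs}
A set of $r$ items has $r$ partitions into parts of size at most $2$, such that every two
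items share a part in at least one of the partitions.
\end{claim}

\begin{proof}
Identify the items with $\mathbb Z_r$. For each $i\in\mathbb Z_r$, take the parts $\{a,i-a\}$.
\end{proof}

ETH~\cite{ImpagliazzoP01} implies, by sparsification~\cite{IPZ01}, that satisfiability of
3-CNF formulas with $\mu$ clauses cannot be decided in time $2^{o(\mu)}$. The quasi-linear
PCP theorem~\cite{BenSassonS08,Dinur07} (see~\cite{DinurM18} for this formulation) provides
constants $\eta,c'>0$ and a polytime map from such formulas to 3-CNF formulas with
$m=O(\mu\log^{c'}\mu)$ clauses. Satisfiable formulas stay satisfiable. Unsatisfiable ones
become {\em far}, meaning that every assignment violates at least $\eta m$ clauses. Taking
$c:=c'+1$ gives the following.

\begin{theorem}[\cite{IPZ01,BenSassonS08,Dinur07}] \label{eth}
Under ETH, no algorithm with running time $2^{O(m/\log^cm)}$ distinguishes satisfiable 3-CNF
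formulas with $m$ clauses from far ones.
\end{theorem}

We also use the following explicit graphs, which can be constructed in time polynomial in
their size.

\begin{theorem}[\cite{LazebnikU95}] \label{girth}
For every prime power $q$ and odd $g\geq 3$, there is a simple $q$-regular bipartite graph
with $q^g$ nodes on each side and girth at least $g+5$.
\end{theorem}

\section{The color partition problem} \label{cp}
An instance of {\em color partition} consists of a set $U$ of $N$ {\em elements} and loopless
edge sets $H_1,\dots,H_J$ on $U$. The edges of $H_j$ are said to have {\em color} $j$. For
$X\sse U$, let $\col(X)$ be the number of colors $j$ such that some edge of $H_j$ has both
ends in $X$. The value of a partition $\Pi$ of $U$ is
$\val(\Pi):=\frac1J\sum_{X\in\Pi}\col(X)$, and $\val^*$ denotes the maximum value. A good
partition thus has many parts, each containing many colors. This section proves the
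following theorem.

\begin{theorem} \label{cpthm}
Let $m$ be sufficiently large, and let $K:=\lfloor(m/\log^{c+1}m)^{1/2}\rfloor$. There is an
integer $D=m^{o(1)}$, $D\geq 1$, for which the following holds. From a 3-CNF formula
$\varphi$ with $m$ clauses, we can construct in time $2^{O(m/\log^cm)}$ a color partition
instance with $J=\binom K2$ such that:
\begin{enumerate}[(i)]
\item if $\varphi$ is satisfiable, then $\val^*\geq N/K$;
\item if $\varphi$ is far, then $\val^*\leq 4DN/J$.
\end{enumerate}
\end{theorem}

Set $\alpha:=1/\log^{c+1}m$, $\gamma:=1/\log\log m$, and $b:=\lceil m^{1/4}\rceil$. Let $r$
be the least integer with $(1+\gamma)^r\geq 10\ln m$, and set
\[
\ell:=2r,\qquad h:=\lceil\alpha^{-\ell}\ln(eb)\rceil,\qquad
\theta:=\lceil 2h\ell\ln(K+1)\rceil,\qquad D:=\lceil 4h\ell m^{\gamma}/\gamma\rceil .
\]
Since $\ell=O\bigl((\log\log m)^2\bigr)$, each of $h,\theta,D$ is $m^{o(1)}$. Split the
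clauses of $\varphi$ into $b$ {\em blocks}, indexed by $[b]$, of at most $2m/b$ clauses each.
We need sets of blocks with a covering property like that of the intersection dispersers
in~\cite{DinurM18}. The routine proof is in Appendix~\ref{append}.

\begin{lemma} \label{sets}
In time $2^{m^{3/4+o(1)}}$ we can find $S_1,\dots,S_K\sse[b]$, each of size at most
$2\alpha b$, with the following property. For any pairwise disjoint $T_1,\dots,T_h\sse[K]$,
each of size at most $\ell$, fewer than $\theta$ blocks lie outside
$\bigcup_{i=1}^h\bigcap_{a\in T_i}S_a$. (An intersection over $T_i=\emptyset$ is $[b]$.)
\end{lemma}

For $a\in[K]$, let $Y_a$ be the set of variables that occur in the blocks of $S_a$, so
$|Y_a|\leq 12\alpha m$. The {\em label graph} $G_\varphi$ has a node $(a,\sigma)$, of
{\em class} $a$, for each assignment $\sigma$ to $Y_a$ that satisfies all clauses in the
blocks of $S_a$. Nodes $(a,\sigma)$ and $(a',\sigma')$ are adjacent if $a\neq a'$ and
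$\sigma,\sigma'$ agree on $Y_a\cap Y_{a'}$. Such an edge has color $\{a,a'\}$, so there are
$J=\binom K2$ colors. A subgraph is {\em rainbow} if its edges have distinct colors. It may
contain many nodes of one class, but each of its nodes has at most one neighbor in any class.

\begin{lemma} \label{sparse}
If $\varphi$ is far, then every rainbow subgraph of $G_\varphi$ with $v$ nodes has at most
$Dv$ edges.
\end{lemma}

\begin{proof}
Suppose that a rainbow subgraph $\Gamma$ has $v$ nodes and more than $Dv$ edges. We may
delete isolated nodes, so $v\leq 2J\leq m$. We find a well-connected part of $\Gamma$ and
read off from it an assignment that violates few clauses.

Let $e(A)$ be the number of edges of $\Gamma$ inside a node set $A$. Following a standard
device from extremal graph theory~\cite{ErdosS70}, choose a nonempty set $A^*$ that maximizes
$e(A)/|A|^{1+\gamma}$. Let $\rho$ be the maximum, $w:=|A^*|$, and $d:=e(A^*)/w=\rho w^\gamma$.
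Then $d\geq\rho>D/m^\gamma\geq 4h\ell/\gamma$. From now on we work in $\Gamma[A^*]$. For any
$A\sse A^*$, the number of edges with an end in $A$ is
\begin{equation} \label{touch}
e(A^*)-e(A^*\sm A)\geq\rho w^{1+\gamma}-\rho(w-|A|)^{1+\gamma}\geq\rho w^\gamma|A|=d|A|.
\end{equation}

\medskip\noindent{\it Short paths avoiding given classes.}
Let $\Phi\sse[K]$ with $|\Phi|\leq h\ell$, so that $|\Phi|\leq\gamma d/4$. We show that any two
nodes $x,x'\in A^*$ are joined by a path with at most $\ell$ interior nodes, none of which
has its class in $\Phi$.

Let $A_0:=\{x\}$. Obtain $A_{i+1}$ from $A_i$ by adding all neighbors of $A_i$ whose class is
not in $\Phi$. As $\Gamma$ is rainbow, at most $|\Phi||A_i|$ of the edges with an end in
$A_i$ fail to lie inside $A_{i+1}$. So \eqref{touch} gives
\[
\rho|A_{i+1}|^{1+\gamma}\geq e(A_{i+1})\geq(1-\gamma/4)\rho w^\gamma|A_i|.
\]
Put $f_i:=\ln(w/|A_i|)$. Taking logarithms and using $-\ln(1-\gamma/4)\leq\gamma/2$, we get
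$(1+\gamma)f_{i+1}\leq f_i+\gamma/2$. Equivalently,
$f_{i+1}-\frac12\leq(f_i-\frac12)/(1+\gamma)$. Since $f_0\leq\ln m$, it follows that
$f_r\leq 0.6<\ln 2$, and so $|A_r|>w/2$. The same holds for the set grown from $x'$, so the
two sets meet. This yields an $x$-$x'$ walk with at most $2r=\ell$ edges in which every node
other than $x,x'$ has its class outside $\Phi$. The walk contains the required path.

\medskip\noindent{\it Decoding an assignment.}
Some node has degree at least $d\geq h$. Take $h$ of its neighbors $x_i=(a_i,\sigma_i)$,
$i\in[h]$. Their classes are distinct. Fix $i\neq i'$. We find $h$ paths between $x_i$ and
$x_{i'}$, one after another, each time letting $\Phi$ be the set of classes of the interior
nodes of the earlier paths. The sets $T_1,\dots,T_h$ of interior classes of these paths are
pairwise disjoint and have size at most $\ell$.

Consider a block in $\bigcap_{a\in T_j}S_a$ for some $j$, and a variable $y$ of this block
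that lies in $Y_{a_i}\cap Y_{a_{i'}}$. Every node on the $j$-th path assigns a value to $y$,
and adjacent nodes agree, so $\sigma_i(y)=\sigma_{i'}(y)$. By Lemma~\ref{sets}, therefore,
fewer than $\theta$ blocks contain a variable on which $\sigma_i$ and $\sigma_{i'}$ disagree.
Applying Lemma~\ref{sets} to the singletons $\{a_i\}$ shows also that fewer than $\theta$
blocks lie outside $\bigcup_iS_{a_i}$. Call a block {\em exceptional} if it is of the latter
kind, or of the former kind for some pair $i,i'$. There are at most $h^2\theta$ such blocks.

Define $\psi(y):=\sigma_i(y)$ for the least $i$ with $y\in Y_{a_i}$, and arbitrarily if there
is no such $i$. A block that is not exceptional lies in some $S_{a_i}$, and $\psi$ agrees
with $\sigma_i$ on its variables, so $\psi$ satisfies its clauses. Thus $\psi$ violates at
most $h^2\theta\cdot 2m/b=m^{3/4+o(1)}<\eta m$ clauses, a contradiction.
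\end{proof}

If $\varphi$ is satisfiable, then $G_\varphi$ has a $K$-clique, but most of its nodes are not
in that clique. We now glue together many copies of $G_\varphi$ so that the copies of the
clique cover every element exactly once.

\begin{proofof}{Theorem~\ref{cpthm}}
Let $q:=2^{\lceil 12\alpha m+\log K\rceil}$, which is at least the number of nodes of
$G_\varphi$. Let $t:=\lceil 2\log K\rceil+1$ and $g:=4t+1$. Take the graph $\mathcal D$ of
Theorem~\ref{girth}, with sides $Z$ and $Z'$. We call the nodes in $Z$ {\em centers}.
Decompose $\mathcal D$ into $q$ perfect matchings, and give each node $x$ of $G_\varphi$ its
own matching, viewed as a bijection $\pi_x:Z\to Z'$.

Set $U:=[K]\times Z'$. For a center $z$ and a node $x$ of class $a$, define
$u(z,x):=(a,\pi_x(z))$. For fixed $z$, the map $x\mapsto u(z,x)$ is injective. For every
center $z$ and every edge $xx'$ of $G_\varphi$ of color $j$, put the edge $u(z,x)u(z,x')$ in
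$H_j$. We say that $z$ {\em generates} this edge. We have
$\log N=O(g\log q)=O(\alpha m\log m)=O(m/\log^cm)$, so the running time is as stated.

For (i), let $x_a$ be the node of class $a$ given by restricting a fixed satisfying
assignment. These $K$ nodes form a clique. Since each $\pi_{x_a}$ is a bijection, the sets
$\{u(z,x_a):a\in[K]\}$, for $z\in Z$, partition $U$ into $N/K$ parts. Each part contains all
$J$ colors.

For (ii), it suffices to show that $\col(X)\leq 4D|X|$ for all $X\sse U$. Choose one edge
inside $X$ of each color that occurs there, and assign it to a center that generates it. Let
$X'\sse X$ be the set of ends of the chosen edges, so $|X'|\leq K^2$. Let $Z_0$ be the set of
centers that receive an edge. The edges assigned to $z\in Z_0$ are the image under
$u(z,\cdot)$ of a rainbow subgraph $\Gamma_z$ of $G_\varphi$ without isolated nodes. Let
$v_z\geq 2$ be its number of nodes. By Lemma~\ref{sparse}, $\col(X)\leq D\sum_zv_z$.

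Form a bipartite graph $I$ on $Z_0\cup X'$ by joining $z$ to $u(z,x)$ for each node $x$ of
$\Gamma_z$. It has $\sum_zv_z$ edges. Dropping the first coordinate of each element maps
distinct edges of $I$ to distinct edges of $\mathcal D$, because the edge $z\pi_x(z)$
determines $x$. So a cycle of $I$ maps to a closed trail of $\mathcal D$, and $I$ has girth
more than $4t$.

Repeatedly delete from $I$ an element of degree at most $2$ or a center of degree at most
$1$. If this stopped at a nonempty graph, then some element would start at least $2^t>K^2$
non-backtracking walks of length $2t$. By the girth bound they would end at distinct
elements, which is impossible. So all of $I$ is deleted, and
\[
\sum_zv_z\leq 2|X'|+|Z_0|\leq 2|X|+\tfrac12\sum_zv_z .
\]
Hence $\sum_zv_z\leq 4|X|$, as required.
\end{proofof}

\section{Hardness of Stackelberg MST} \label{hard}
We can now state the main theorem.

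\begin{theorem} \label{hardthm}
Assume ETH, and let $0<\e<1/2$. There is no polytime
$O\bigl((\log n)^{1/2-\e}\bigr)$-approximation for \smst, even on simple graphs whose red
edges form a spanning tree. The same holds for the ratios $O(k^{1/2-\e})$ and
$O\bigl((1+\log W)^{1/2-\e}\bigr)$.
\end{theorem}

\paragraph{Translation from color partition.}
Take a color partition instance $(U,H_1,\dots,H_J)$ and an integer $L\geq 1$. Let
$\Delta:=2J$, and let $t_i:=\Delta^{-i}$ for $i=0,\dots,L$. Let $\mathcal T$ be the complete
$\Delta$-ary tree of depth $L$, with root $o$. Name the children of an internal node $s$ as
$s^{j,0},s^{j,1}$ for $j\in[J]$. Let $\Lambda(s)$ be the set of leaves in the subtree of $s$,
and let $\lambda(s)$ be the leftmost one. The \smst{} instance has node set
$V:=U\times\Lambda(o)$ and the following edges.
\begin{itemize}
\item For each $u\in U$, each $i\in[L]$, and each $s$ at depth $i-1$, a path of red edges of
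cost $t_i$ joins the nodes $(u,\lambda(s'))$, where $s'$ ranges over the children of $s$.
\item A path of red edges of cost $t_0=1$ joins the nodes $(u,\lambda(o))$, for $u\in U$.
\item For each $i\in[L]$, each $s$ at depth $i-1$, each $j\in[J]$, and each edge $uv\in H_j$
(oriented arbitrarily), a blue edge joins $(u,\lambda(s^{j,0}))$ to $(v,\lambda(s^{j,1}))$.
We say that this edge has {\em depth} $i$.
\end{itemize}
The graph is simple, and the red edges form a spanning tree. For $i=0,\dots,L$, the
components of $(V,R_{<t_i})$ are the sets $\{u\}\times\Lambda(s)$ with $s$ at depth $i$.

\begin{lemma} \label{translate}
\begin{enumerate}[(i)]
\item Any partition $\Pi$ of $U$ yields prices with revenue $\frac L2\val(\Pi)$.
\item We have $\OPT\leq\frac L2\val^*+N+\frac{LN}{2J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), consider each internal node $s$, each $j$, and each $X\in\Pi$ that contains an edge
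of $H_j$. Pick one such edge, and select the corresponding blue edge at $s$. Let $F_i$ be the
set of selected edges of depth $i$. Every edge of $R_{<t_i}\cup F_{i+1}\cup\dots\cup F_L$
lies inside a set $X\times\Lambda(s)$ with $X\in\Pi$ and $s$ at depth $i$, and $F_i$ is a
matching on these sets. So Lemma~\ref{kruskal}(ii) lets us sell $F_i$ at price $t_i$ for all
$i$. Each depth earns $t_i\cdot\Delta^{i-1}J\val(\Pi)=\val(\Pi)/2$.

For (ii), fix any prices. No edge of price more than $t_0$ is bought. Give a bought blue edge
{\em rank} $i<L$ if its price is in $(t_{i+1},t_i]$, and rank $L$ if its price is at most
$t_L$.

We first set aside the bought edges whose rank exceeds their depth. The blue edges of depth
$i$ touch at most $N\Delta^i$ nodes, so at most $N\Delta^i$ of them are bought. Those set
aside have price at most $t_{i+1}$, so they earn at most $N/\Delta$. Over all depths, this
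amounts to at most $LN/(2J)$.

Let $F_i$ be the set of remaining edges of rank $i$. They all have depth at least $i$. Put
$E_i:=R_{<t_i}\cup F_{i+1}\cup\dots\cup F_L$. Then $E_L=\emptyset$, and for $i<L$ all edges of
$E_i$ have weight at most $t_{i+1}$. By Lemma~\ref{kruskal}(i), $F_i$ is free over $E_i$.

Every blue edge in $E_i$ has depth more than $i$, and so lies inside $U\times\Lambda(s)$ for
a single node $s$ at depth $i$. Hence there is a partition $\Pi_s$ of $U$ for each node $s$
of $\mathcal T$, such that the components of $(V,E_i)$ are the sets $X\times\Lambda(s)$ with
$s$ at depth $i$ and $X\in\Pi_s$. For $i\geq 1$ we have $E_i\cup F_i\sse E_{i-1}$. So if $s'$
is a child of $s$, then $\Pi_{s'}$ refines $\Pi_s$, and we define
\[
\delta_{s'}:=|\Pi_{s'}|-|\Pi_s|\geq 0 .
\]

Fix $i\geq 1$. An edge of $F_i$ lies inside a component of $(V,E_{i-1})$ and has depth at
least $i$. It therefore lies inside
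$X\times\bigl(\Lambda(s^{j,0})\cup\Lambda(s^{j,1})\bigr)$ for some $s$ at depth $i-1$, some
$X\in\Pi_s$, and some $j$. Fix $s$, $X$, and $j$. Suppose that $X$ splits into $n_0$ parts in
$\Pi_{s^{j,0}}$ and into $n_1$ parts in $\Pi_{s^{j,1}}$. The edges of $F_i$ in question form
a forest on the corresponding $n_0+n_1$ components of $(V,E_i)$. An edge between the two
groups of components can only come from an edge of $H_j$ inside $X$. So the forest has at
most $(n_0-1)+(n_1-1)$ edges, plus one more if color $j$ occurs in $X$.

Summing over $X$ and $j$, the edges of $F_i$ below $s$ number at most
$\sum_{s'\text{ child of }s}\delta_{s'}+J\val(\Pi_s)$. Multiplying by $t_i$, and summing over
$s$ and $i$, gives
\[
\sum_{i=1}^Lt_i|F_i|\leq\sum_{s\neq o}\Delta^{-\mathrm{depth}(s)}\delta_s+\frac L2\val^*.
\]
A uniformly random root-leaf chain contains $s$ with probability
$\Delta^{-\mathrm{depth}(s)}$. So the sum on the right is at most the largest total
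$\delta$-value of a chain. Along any chain this total telescopes to $N-|\Pi_o|$, because
$\Pi_s$ consists of singletons when $s$ is a leaf. Finally, $F_0$ is free over $E_0$, so
$t_0|F_0|\leq|\Pi_o|$. Adding the bounds proves (ii).
\end{proof}

\begin{proofof}{Theorem~\ref{hardthm}}
Given $\varphi$ with $m$ clauses, apply Theorem~\ref{cpthm} and then the translation with
$L:=K^2$. The instance has $n=N\Delta^L$ nodes, so
\[
\log n=\log N+O(K^2\log K)=O(m/\log^cm).
\]
Constructing it and running any polytime algorithm on it takes time $2^{O(m/\log^cm)}$. Also
$k=L+1$ and $W=\Delta^L\leq n$, so each of $\log n$, $k$, and $1+\log W$ is at most $m$ for
large $m$.

We now apply Lemma~\ref{translate}. If $\varphi$ is satisfiable, then $\OPT\geq KN/2$. If
$\varphi$ is far, then, since $2J\geq K^2/2$,
\[
\OPT\leq\frac{K^2}{2}\cdot\frac{4DN}{J}+N+\frac{K^2N}{2J}\leq 8DN+3N\leq 11DN .
\]
The ratio of these two bounds is $K/(22D)=m^{1/2-o(1)}$. An algorithm with any of the stated
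guarantees has ratio $O(m^{1/2-\e})$ on this instance. So for large $m$, its revenue exceeds
$11DN$ if $\varphi$ is satisfiable, and does not if $\varphi$ is far. This contradicts
Theorem~\ref{eth}.
\end{proofof}

\subsection{The limit of the translation} \label{limit}
No stronger hardness result for color partition can raise the exponent $1/2$ by way of
Lemma~\ref{translate}. Note that $L\leq\log n$ in the translated instances. We may assume that
every element is the end of some edge, since the other elements can be deleted.

\begin{claim}
There is an $O(\sqrt L)$-approximation for the translated instances with $J\geq\sqrt L$.
\end{claim}

\begin{proof}
Pricing all blue edges at $t_0$ earns at least $N/2$. A maximum-weight matching gives the best
partition into parts of size at most $2$. If its value is $\val_2$, then
Lemma~\ref{translate}(i) lets us earn $L\val_2/2$. In an optimal partition, the parts with
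more than $\sqrt L$ elements contribute at most $N/\sqrt L$. By Claim~\ref{pairs}, the other
parts contribute at most $\sqrt L\val_2$. So Lemma~\ref{translate}(ii) gives
$\OPT=O(\sqrt L)\cdot\max\{N,L\val_2\}$.
\end{proof}

\section{A sublogarithmic approximation} \label{alg}
We now extend the idea of Section~\ref{limit} to arbitrary instances, at the cost of working
with only a few price scales at a time.

\begin{theorem} \label{algthm}
There is a deterministic polytime $O(\log n/\sqrt{\log\log n})$-approximation for \smst.
\end{theorem}

For $i\in\mathbb Z$, call the components of $(V,R_{<2^i})$ the {\em level-$i$ clusters}. A
cluster is {\em active} if a blue edge leaves it. Let $r_i$ be the largest size of a blue set
that is free over $R_{<2^i}$, and let $Q:=\max_i2^ir_i$. The maximum can be found by trying
$i=\lfloor\log c_e\rfloor$ for each positive red cost, and a single price earns $Q$. If
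$Q=0$, then $\OPT=0$, so assume that $Q>0$. The number of active level-$i$ clusters is at
most $2r_i\leq 2Q/2^i$.

A family $(F_i)$ of blue sets is {\em valid} if each $F_i$ is free over
$R_{<2^i}\cup\bigcup_{j<i}F_j$. Its {\em value} is $\sum_i2^i|F_i|$, and
Lemma~\ref{kruskal}(ii) turns it into prices with that revenue. Deleting edges preserves
validity. We may assume that $n$ is large. Set
\[
\tau:=\lfloor\tfrac12\log\log n\rfloor,\qquad\kappa:=\lceil\sqrt\tau\,\rceil,\qquad
M:=\kappa 2^\tau .
\]

\begin{lemma} \label{window}
Let $I=\{i_0,\dots,i_0+\tau-1\}$. We can find in polytime prices whose revenue is
$\Omega(1/\sqrt\tau)$ times the value of every valid family $(F_i)_{i\in I}$.
\end{lemma}

\begin{proof}
All levels in this proof belong to $I$. Call the active level-$i_0$ clusters {\em atoms}. Each
edge of a valid family joins two distinct atoms. A cluster is {\em light} if it contains at
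most $M$ atoms. The number of level-$i$ clusters that are not light is at most
$2Q/(2^{i_0}M)\leq 2Q/(\kappa 2^i)$. We return the best of three solutions. The first is the
single price that earns $Q$.

\medskip\noindent{\it Second solution: disjoint active clusters.}
Give an active level-$i$ cluster weight $2^i$. Dynamic programming on the laminar family of
clusters finds a collection of pairwise disjoint active clusters of maximum total weight,
say $A$. For each cluster $C$ in the collection, fix a blue edge $e_C$ leaving it. Draw an arc
from $C$ to the cluster of the collection, if any, that contains the other end of $e_C$. This
digraph has no loops and has out-degree at most $1$, so we can properly color it with three
colors. Keep the heaviest color class, and put $e_C$ in $F_i$ for each kept level-$i$ cluster
$C$. Since $e_C$ is the only chosen edge that touches $C$, the family is valid. Its value is
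at least $A/3$.

\medskip\noindent{\it Third solution: disjoint pieces.}
A {\em level-$i$ piece} $Y$ is a union of one or two light level-$i$ clusters. Let $v(Y)$ be
the best value of a valid family that uses only edges inside $Y$ and only levels below $i$.
Such a family is a forest on at most $2M$ atoms, with a level on each edge, and its validity
depends only on these data. So we can compute $v(Y)$ by trying at most
$(2M\tau+1)^{2M}=n^{o(1)}$ possibilities.

The union of such families over pairwise disjoint pieces is valid. Indeed, a piece that uses
level $j$ is a union of level-$j$ clusters, and no edge from another piece touches it.

Let $P$ be the maximum total value of pairwise disjoint pieces. We obtain $P/2$ by the
local-ratio method~\cite{BarNoy01}. Discard the pieces of nonpositive value, and stop if none
remain. Otherwise take a piece $Y$ of lowest level, subtract $v(Y)$ from the value of every
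piece that meets $Y$ (including $Y$), and recurse. Add $Y$ to the result if this keeps the
pieces disjoint. Every remaining piece that meets $Y$ contains one of the clusters of $Y$, so
a disjoint collection has at most two such pieces, while our result has at least one. The
factor $2$ follows by induction.

\medskip\noindent{\it Analysis.}
Fix a valid family $(F_i)_{i\in I}$. Call the components of
$(V,R_{<2^i}\cup\bigcup_{j<i}F_j)$ the {\em level-$i$ territories}. They form a rooted forest,
in which the parent of a level-$i$ territory is the level-$(i+1)$ territory containing it. A
level-$i$ territory is {\em good} if it is a union of at most $\kappa$ light level-$i$
clusters, and {\em bad} otherwise. If a territory has more than one cluster, all of its
clusters are active. Hence at most $2Q/(\kappa 2^i)$ level-$i$ territories have more than
$\kappa$ clusters, and at most $4Q/(\kappa 2^i)$ are bad.

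A good territory is {\em maximal} if it has no good proper ancestor. The maximal good
territories are pairwise disjoint. An edge of $F_i$ is {\em internal} if it lies inside a
maximal good territory of level more than $i$. Applying Claim~\ref{pairs} to the clusters of
a maximal good territory, we can split it into pieces that retain a $1/\kappa$ fraction of
the value of its internal edges. So the internal edges have total value at most $\kappa P$.

Consider an edge of $F_i$ that is not internal. The two level-$i$ territories at its ends have
the same proper ancestors, if any, and these all contain the edge. None of these ancestors is
good, so each of the two territories is bad or maximal good. As $F_i$ is a forest on the
level-$i$ territories, its non-internal edges number at most $4Q/(\kappa 2^i)+a_i$. Here $a_i$
is the number of maximal good level-$i$ territories that an edge of $F_i$ leaves. Each of
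these contains an active level-$i$ cluster. Choosing one from each, over all $i$, gives
pairwise disjoint clusters, so $\sum_i2^ia_i\leq A$. Altogether,
\[
\sum_{i\in I}2^i|F_i|\leq\frac{4\tau Q}{\kappa}+A+\kappa P
=O(\sqrt\tau)\cdot\max\{Q,A/3,P/2\}. \qedhere
\]
\end{proof}

\begin{proofof}{Theorem~\ref{algthm}}
Given optimal prices, let $F_i$ be the set of bought blue edges with price in
$[2^i,2^{i+1})$. By Lemma~\ref{kruskal}(i), this family is valid, and its value is at least
$\OPT/2$. Since $2^i|F_i|\leq Q$, we have $F_i=\emptyset$ when $2^i>Q$. The levels with
$2^i<Q/(4n)$ contribute at most $Q/4\leq\OPT/4$, as fewer than $n$ edges are bought. The
remaining levels number at most $\log n+3$ and carry value at least $\OPT/4$.

Cover these levels by $O(\log n/\tau)$ windows of $\tau$ consecutive levels, apply
Lemma~\ref{window} to each window, and return the best solution. Some window carries value
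$\Omega(\tau/\log n)\cdot\OPT$, so the revenue is $\Omega(\sqrt\tau/\log n)\cdot\OPT$.
\end{proofof}

\appendix

\section{Proof of Lemma~\ref{sets}} \label{append}
Put each block in each $S_a$ independently with probability $\alpha$. By a Chernoff bound,
the probability that some $S_a$ has more than $2\alpha b$ blocks is at most
$Ke^{-\alpha b/3}=o(1)$.

Fix pairwise disjoint sets $T_1,\dots,T_h$, each of size at most $\ell$. A given block lies in
$\bigcap_{a\in T_i}S_a$ with probability at least $\alpha^\ell$, and these events are
independent for different $i$. So the block lies in none of the $h$ intersections with
probability at most $(1-\alpha^\ell)^h\leq 1/(eb)$. Different blocks are independent, so the
probability that at least $\theta$ blocks lie in none of them is at most
$b^\theta(eb)^{-\theta}=e^{-\theta}$. There are at most $(K+1)^{h\ell}\leq e^{\theta/2}$
choices of $T_1,\dots,T_h$. The covering property therefore fails with probability at most
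$e^{-\theta/2}=o(1)$.

Hence suitable sets exist when $m$ is large. To find them, try all $2^{Kb}$ candidates, and
test each one against all choices of $T_1,\dots,T_h$. Since $Kb\leq 2m^{3/4}$ and
$(K+1)^{h\ell}=2^{m^{o(1)}}$, this takes time $2^{m^{3/4+o(1)}}$. \hfill\qed

\end{document}
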